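\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\1}[1]{\mathbf{1}[#1]}
\newcommand{\CM}{\mathbb{C}^2(\mathbf d)}
\newcommand{\CX}{\mathbb{C}_n^2(\xi)}
\newcommand{\SAT}{\Pr[\,\phi\text{ is SAT}\,]}
\newenvironment{myproof}{\noindent{\it Proof.\ }}{\hfill$\Box$\vspace{3mm}}
\allowdisplaybreaks[1]

\title{Satisfiability Probability of Critical Random 2-SAT in Configuration Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Satisfiability Probability of Critical Random 2-SAT}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The location of the satisfiability threshold of Random 2-SAT is known in many models. Much less is known at the threshold itself. Even for uniformly random formulas with $n$ variables and $n$ clauses, it has been open whether the probability of satisfiability converges.

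We study this question in the configuration model, where the numbers of occurrences of the variables are independent copies of a random variable $\xi$. For power law $\xi$, Omelchenko and Bulatov showed that the threshold is at $\E\xi^2=3\E\xi$.

We remove the power law assumption and find the limiting probability at the threshold. It is a universal constant if $\Pr[\xi\ge x]=O(x^{-3})$, and it depends only on $\alpha$ if $\Pr[\xi\ge x]\sim cx^{-\alpha}$ with $2<\alpha<3$. These results come from a limit theorem for the whole scaling window of formulas with prescribed degrees. In particular, a uniformly random 2-CNF with $n+\lambda n^{2/3}$ clauses is satisfiable with probability tending to a limit $\Phi(\lambda)$, which we express as a convergent series of Brownian integrals.
\end{abstract}

\section{Introduction}

Random 2-SAT is the best understood case of the Random Satisfiability problem. A uniformly random 2-CNF with $n$ variables and $m$ clauses has a sharp threshold at $m/n=1$ \cite{CR,Goerdt}. Bollob\'as, Borgs, Chayes, Kim, and Wilson \cite{BBCKW} proved that the transition takes place in the window $m=n+\lambda n^{2/3}$, and bounded the probability of satisfiability there. The left edge of the window, $\lambda\to-\infty$, was described more precisely by Kim \cite{Kim} and Dovgal \cite{Dovgal}. For fixed $\lambda$, Dovgal, de Panafieu, and Ravelomanana \cite{DPR} posed the problem of computing the limiting probability. They enumerated satisfiable formulas exactly and obtained the non-rigorous prediction $0.90622\ldots$ for $\lambda=0$. The existence of the limit is recorded as open by Basse-O'Connor and Skj{\o}tt \cite{BS}.

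Another line of research concerns non-uniform formulas. Thresholds have been located for scale-free instances \cite{ABL}, for arbitrary variable probabilities \cite{FR}, and for an inhomogeneous model \cite{HS}. In the configuration model one first fixes the degree (the number of occurrences) of every variable, and then pairs the occurrences at random. Cooper, Frieze, and Sorkin \cite{CFS} found the threshold for prescribed literal degrees not exceeding $n^{1/11}$, assuming a constant gap from criticality.

The work closest to ours is that of Omelchenko and Bulatov \cite{OB}; see \cite{OB21} for longer clauses. They take the degrees to be independent copies of a random variable $\xi$ whose tail $F_\xi(x)=\Pr[\xi\ge x]$ satisfies
\begin{equation}\label{eq:tail}
Wx^{-\alpha}\le F_\xi(x)\le Vx^{-\alpha}\qquad(x=1,2,\dots)
\end{equation}
for positive constants $V,W,\alpha$. They prove that the formula is satisfiable with high probability (w.h.p.) if $\E\xi^2<3\E\xi$, and unsatisfiable w.h.p.\ if $\alpha\le2$ or $\E\xi^2>3\E\xi$. The case of equality is left open. We settle it as follows.

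\begin{theorem}\label{thm:iid}
Let $\xi$ be any positive integer-valued random variable, and let $\phi$ be a random 2-CNF in the configuration model with degrees distributed as $\xi$. Then
\[
\lim_{n\to\infty}\SAT=\begin{cases}
1,&\text{when }\E\xi^2<3\E\xi,\\
0,&\text{when }\E\xi^2>3\E\xi\text{ or }\E\xi^2=\infty,\\
\Phi(0),&\text{when }\E\xi^2=3\E\xi,\ F_\xi(x)=O(x^{-3}),\\
p_\alpha,&\text{when }\E\xi^2=3\E\xi,\ F_\xi(x)\sim cx^{-\alpha},\ 2<\alpha<3.
\end{cases}
\]
Here $\Phi(0)\in(0,1)$ is the absolute constant given by \eqref{eq:Phi}, and $p_\alpha\in(0,1)$, given by \eqref{eq:palpha}, depends only on $\alpha$. If $\E\xi^2=3\E\xi$ and we only assume \eqref{eq:tail} with $2<\alpha<3$, then the probability stays bounded away from $0$ and $1$.
\end{theorem}

The first two cases drop the assumption \eqref{eq:tail} from the theorem of \cite{OB}. The main contribution is the critical case. We derive it from Theorem~\ref{thm:main}, which gives the limiting probability throughout the scaling window for prescribed degrees. That theorem also applies to the uniform model, where it proves that the limit sought in \cite{DPR,BS} exists and identifies it (Corollary~\ref{cor:uniform}). We do not evaluate $\Phi(0)$ numerically; it is the constant estimated in \cite{DPR}.

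Below the window we count the bicycles of \cite{CR}. Inside the window we apply inclusion--exclusion to the contradictory components of the formula. The key point is that a given subformula is a union of such components exactly when unit propagation started from it meets no conflict. Each factorial moment therefore splits into a count of subformulas and the survival probability of a killed process. A switching argument shows that large components can be neglected. Above the window we use monotonicity.

Several ingredients come from earlier work. Contradictory components and their kernels were studied in \cite{Dovgal,DPR}, and the set of literals implying their own negation is the spine of \cite{BBCKW}. Unit propagation in 2-SAT was analyzed in \cite{CFS,OB,BS}. The limit process is that of Aldous and Limic \cite{Aldous,AL}, whose heavy-tailed version appears for graphs with given degrees in \cite{DHLS}. The exponential clocks follow Janson and Luczak \cite{JL}, and the optional stopping bound is in the spirit of Nachmias and Peres \cite{NP}. Our window parameter is analogous to that of Hatami and Molloy \cite{HM} for the giant component. The corresponding scaling limit for random digraphs is due to Goldschmidt and Stephenson \cite{GS}.

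\section{Notation and preliminaries}

We write $(d)_k=d(d-1)\cdots(d-k+1)$, $y^+=\max(y,0)$, and $\psi(y)=e^{-y}-1+y\ge0$. Convergence in distribution is denoted by $\Rightarrow$. The symbols $O_P$ and $o_P$ refer to bounds in probability.

\subsection{Configuration model}

Let $\mathbf d=(d_1\ge d_2\ge\cdots)$ be a finite sequence of degrees with even sum, padded with zeros. Variable $v_i$ receives $d_i$ labelled \emph{clones}. Every clone gets an independent uniform sign, which determines its literal. A uniform perfect matching of the clones then gives the clauses. We write $\phi\sim\CM$ for the resulting formula. In the model $\CX$ of \cite{OB}, the degrees are $n$ independent copies of $\xi$ conditioned on an even sum. If $\xi$ is always odd, $n$ is taken even.

Put $\Delta=d_1$ and
\[
S=\sum_id_i,\qquad Q=\sum_id_i(d_i-3),\qquad R=\sum_i(d_i)_3,\qquad \Lambda=\frac{Q}{R^{2/3}},
\]
with $\Lambda=-\infty$ if $R=0$. Also put $\nu=\sum_i(d_i)_2/(2S)=1+Q/(2S)$. We will use
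\begin{equation}\label{eq:basic}
R-2S-3Q=\sum_id_i(d_i-3)^2\ge0,\qquad \Delta^3\le\tfrac92R\ \text{ if }R>0.
\end{equation}
Degree sequences depend on an index $n\to\infty$, and we always assume $S\to\infty$.

A \emph{subformula} $K$ is a set of $|K|$ disjoint pairs of signed clones. Then
\begin{equation}\label{eq:prob}
\Pr[K\subseteq\phi]=\prod_{k=1}^{|K|}\frac1{4(S-2k+1)}=(4S)^{-|K|}e^{O(|K|^2/S)}\qquad(|K|\le S/4).
\end{equation}
The clones of the variables of $K$ that are not used in $K$ are called \emph{free}.

\subsection{Critical degree sequences}

\begin{definition}\label{def:critical}
Let $\lambda\in\mathbb R$, $\kappa\ge0$, and let $\theta=(\theta_i)$ satisfy $\sum\theta_i^3<\infty$. Suppose that $\kappa>0$ or $\sum\theta_i^2=\infty$. We call $\mathbf d$ \emph{critical with parameters $(\lambda,\kappa,\theta)$} if for some $a=a_n\to\infty$
\[
\frac{Q}{4a^2}\to\lambda,\qquad\frac{R}{8a^3}\to\kappa+\sum_i\theta_i^3,\qquad\rho_i:=\frac{d_i}{2a}\to\theta_i\ \text{ for every }i.
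\]
In this case we put $\ell=S/(2a^2)$ and $\tau=a\ell$.
\end{definition}

\begin{lemma}\label{lem:scales}
For a critical sequence, $\ell\to\infty$, $\ell=O(a)$, $\ell(\nu-1)\to\lambda$, and $\sum\rho_i^3=O(1)$. Moreover, $\lim_{I\to\infty}\limsup_n\sum_{i>I}\rho_i^4=0$.
\end{lemma}

\begin{myproof}
By \eqref{eq:basic}, $S=O(a^3)$, so $\ell=O(a)$. Since $d^3\le5(d)_3+4d$, we get $\sum\rho_i^3=O(1)$. The last claim follows because $\rho_I\to\theta_I$ and $\theta_I\to0$ as $I\to\infty$. Also $\ell(\nu-1)=Q/(4a^2)$.

Finally, $\ell+Q/(4a^2)=\sum(d_i)_2/(4a^2)$. This tends to infinity if $\sum\theta_i^2=\infty$. If $\kappa>0$, it tends to infinity because it is at least $\rho_I^{-1}\sum_{i>I}(d_i)_3/(8a^3)$ for every $I$.
\end{myproof}

Let $B$ be a standard Brownian motion, and let $E_i$ be exponential with rate $\theta_i$, all independent. For $x\ge0$ and $J\subseteq\mathbb N$ with $\sum_{i\in J}\theta_i<\infty$, define
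\[
X(t)=x+\sqrt\kappa B(t)+\Big(\lambda-\sum_{i\in J}\theta_i^2\Big)t-\frac{\kappa t^2}2+\sum_{i\notin J}\theta_i\big(\1{E_i\le t}-\theta_it\big).
\]
Let $T_y=\inf\{t:X(t)\le y\}$ and
\[
q(x,J)=\E\exp\Big(-\frac12\int_0^{T_0}X(t)\,dt\Big).
\]
We also use the function $\Psi(b)=-\lambda b+\kappa b^2/2+\sum_i\theta_i\psi(b\theta_i)$. The assumption on $\kappa$ and $\theta$ gives $\Psi(b)/b\to\infty$ as $b\to\infty$.

\begin{lemma}\label{lem:hit}
Almost surely, every $T_y$ is finite and $T_{-\varepsilon}-T_\varepsilon\to0$ as $\varepsilon\downarrow0$. In particular, $q(x,J)>0$.
\end{lemma}

\begin{myproof}
We have $\E X(t)\le x-\Psi(t)$ and $\Var X(t)=O(t)$. Hence $X(t)\to-\infty$ in probability, and $T_y<\infty$.

Realize $E_i$ as the first point of a Poisson process $\Pi_i$ of rate $\theta_i$. Put $Z(t)=\sqrt\kappa B(t)+\lambda t+\sum_i\theta_i(\Pi_i(t)-\theta_it)$. Then $Z-X$ is nondecreasing. The L\'evy process $Z$ has no negative jumps and has unbounded variation. Such a process enters $(-\infty,0)$ immediately \cite[Theorem VII.1]{Bertoin}. Now $T_{-\varepsilon}-T_\varepsilon$ is at most the time $Z$ needs to fall by $2\varepsilon$ after $T_\varepsilon$. By the strong Markov property this tends to $0$ in probability. Monotonicity in $\varepsilon$ gives almost sure convergence.
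\end{myproof}

\subsection{Contradictory components and bicycles}

A clause $(l\vee l')$ gives the arcs $\bar l\to l'$ and $\bar l'\to l$ of the implication digraph. We write $l\leadsto l'$ if there is a directed path, which is equivalent to $\bar l'\leadsto\bar l$.

A nonempty subformula is \emph{strong} if its implication digraph, on both literals of each of its variables, is strongly connected. A \emph{contradictory component} of $\phi$ is a maximal strong subformula of $\phi$. These correspond to the strongly connected components that contain a complementary pair of literals. Their union is the \emph{core}. A 2-CNF is satisfiable if and only if its core is empty \cite{APT}.

In a strong subformula every variable occurs with both signs. If $v$ occurs exactly twice, replacing $(l\vee v),(\bar v\vee l')$ by $(l\vee l')$ preserves strength, and so does the reverse operation of \emph{subdividing} a clause. A \emph{cycle}, in which every variable occurs once with each sign, is not strong. Hence every strong subformula is a subdivision of a unique \emph{kernel}, that is, a strong subformula in which every variable occurs at least three times.

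A \emph{chain} consists of distinct variables $u_1,\dots,u_s$, each with an \emph{entry} clone and an \emph{exit} clone of opposite signs, such that the exit of $u_t$ is matched to the entry of $u_{t+1}$. It is a \emph{bicycle} if the entry of $u_1$ and the exit of $u_s$ are matched to two further clones of $u_1,\dots,u_s$. The next lemma is a slight variant of an observation in \cite{CR}.

\begin{lemma}\label{lem:bicycle}
Every strong subformula $K$ contains a bicycle.
\end{lemma}

\begin{myproof}
Take a longest chain in $K$. The partners of its first entry and last exit belong to its own variables. So it is a bicycle unless these two clones are matched to each other, forming a cycle. In that case some variable of the cycle has a third clone $c$ in $K$. Rotate the cycle, and reverse it if necessary, so that this variable is last and its exit has the sign of $c$. Making $c$ the exit gives a longest chain that is a bicycle.
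\end{myproof}

\subsection{The main result}

Let $q_\lambda(x)$ denote $q(x,\emptyset)$ for $\kappa=1$ and $\theta=0$, so that $X(t)=x+B(t)+\lambda t-t^2/2$. Take $2r$ labelled variables with three labelled clones each. Let $s_r$ be the number of ways to sign and match these clones into a strong formula. Define $c_r$ and $b_r$ by the formal identity
\[
c_r=\frac{s_r}{(2r)!\,288^r},\qquad 1+\sum_{r\ge1}b_rz^r=\exp\Big(-\sum_{r\ge1}c_rz^r\Big).
\]
For example, $s_1=36$ and $b_1=-1/16$, matching the constant found in \cite{Kim}. Put
\begin{equation}\label{eq:Phi}
\Phi(\lambda)=1+\sum_{r\ge1}\frac{b_r}{(3r-1)!}\int_0^\infty L^{3r-1}e^{\lambda L}q_\lambda(2L)\,dL.
\end{equation}

\begin{theorem}\label{thm:main}
The series \eqref{eq:Phi} converges absolutely, and $0<\Phi(\lambda)<1$. For $\phi\sim\CM$,
\[
\SAT\to\begin{cases}
1,&\text{when }\Lambda\to-\infty,\\
\Phi(\lambda),&\text{when }\Lambda\to\lambda\in\mathbb R\text{ and }\Delta^3=o(R),\\
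0,&\text{when }\Lambda\to+\infty.
\end{cases}
\]
More generally, if $\mathbf d$ is critical with parameters $(\lambda,\kappa,\theta)$, then the probability tends to the number $\Phi(\lambda,\kappa,\theta)<1$ given by \eqref{eq:general}.
\end{theorem}

The first and third cases need no bound on the maximum degree.

\begin{corollary}\label{cor:uniform}
Let $\phi$ be a uniformly random set of $m=n+(\lambda+o(1))n^{2/3}$ clauses, each on two distinct variables out of $n$. Then $\SAT\to\Phi(\lambda)$.
\end{corollary}

Sections~\ref{sec:sub}--\ref{sec:super} treat the three ranges of $\Lambda$, and Section~\ref{sec:iid} proves Theorem~\ref{thm:iid}.

\section{Satisfiability of $\CM$, when $\Lambda\to-\infty$}\label{sec:sub}

Here a first moment computation is enough.

\begin{proposition}\label{prop:sub}
If $\Lambda\le-1$, then $\SAT\ge1-C\Lambda^{-2}-o(1)$. The constant $C$ is absolute, and the $o(1)$ term depends only on $S$.
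\end{proposition}

\begin{myproof}
If $R=0$ there is no kernel and $\phi$ is satisfiable, so let $R>0$. By Lemma~\ref{lem:bicycle} it suffices to count bicycles.

A bicycle on $s$ variables has $s+1$ clauses. A variable with only an entry and an exit can be chosen, with its signed clones, in $\sum2(d_i)_2=4S\nu$ ways. For a variable with one further clone there are $4R$ ways. With two further clones there are $8\sum(d_i)_4=O(R^{4/3})$ ways, by \eqref{eq:basic}. By \eqref{eq:prob}, the expected number of bicycles with $s\le\sqrt S$ is at most a constant times
\[
\sum_{s\ge2}\frac{s^2R^2\nu^{s-2}}{S^3}+\sum_{s\ge1}\frac{sR^{4/3}\nu^{s-1}}{S^2}=O\Big(\frac{R^2}{|Q|^3}+\frac{R^{4/3}}{Q^2}\Big)=O(\Lambda^{-2}),
\]
since $2S(1-\nu)=|Q|$.

A longer bicycle contains a chain with $k=\lfloor\sqrt S\rfloor$ clauses. The expected number of the clause sets of such chains is $O(S\nu^{k-1})$. If $\nu\le5/6$, this is $o(1)$. Otherwise \eqref{eq:basic} gives $R\ge S(6\nu-4)\ge S$. Then $1-\nu\ge R^{2/3}/(2S)\ge S^{-1/3}/2$, and the bound is again $o(1)$.
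\end{myproof}

\section{Satisfiability of $\CM$, when $\mathbf d$ is critical}\label{sec:window}

Throughout this section $\mathbf d$ is critical with parameters $(\lambda,\kappa,\theta)$.

\subsection{Unit propagation}

We expose $\phi$ by the following procedure. Every clone whose partner is still unknown is \emph{active}, \emph{passive}, or \emph{untouched}. In one step we select the active clone with the least label and reveal its partner $c$.
\begin{itemize}
\item If $c$ is active, we stop and declare a \emph{conflict}.
\item If $c$ is passive, no other clone changes its status.
\item If $c$ is untouched, we reveal the signs of all clones of its variable and declare the literal of $c$ \emph{true}. The other clones of this literal become passive, and the clones of the opposite literal become active.
\end{itemize}
The procedure \emph{succeeds} if it runs out of active clones without a conflict. \emph{Propagation from a subformula $K\subseteq\phi$} starts with the free clones of $K$ active and all clones of other variables untouched. \emph{Propagation from a literal $l$} starts by declaring $l$ true, making its clones passive and those of $\bar l$ active.

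\begin{lemma}\label{lem:key}
Let $K_1,\dots,K_j\subseteq\phi$ be strong and have no variables in common. They are all contradictory components if and only if propagation from their union $K$ succeeds.
\end{lemma}

\begin{myproof}
Suppose it succeeds. No true literal belongs to a variable of $K$. Every arc that starts at a true literal ends at a true literal. So does every arc that starts at a literal of a variable of $K$ and does not come from a clause of $K$. Thus no path returns to $K$ after leaving it, and each $K_s$ is maximal.

Suppose instead that two active clones with literals $l,l'$ are matched. The negation of the literal of an active clone is reachable from $K$. So $K_s\leadsto\bar l\to l'\leadsto K_t$ for some $s,t$. Negating this path gives $K_t\leadsto K_s$. Hence the clause $(l\vee l')\notin K$ lies in the component containing $K_s$.
\end{myproof}

When a step reaches an untouched variable $v_i$, it activates $\eta_i\sim\mathrm{Bin}(d_i-1,1/2)$ clones. For $d_i\ge1$ put
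\begin{equation}\label{eq:moments}
\begin{aligned}
\zeta_i&=\frac{\rho_i\E(\eta_i-1)}a=\frac{d_i(d_i-3)}{4a^2},\\
\sigma_i^2&=\frac{\rho_i\E(\eta_i-1)^2}{a^2}=\frac{(d_i)_3-2d_i(d_i-3)}{8a^3}.
\end{aligned}
\end{equation}
Then $|\zeta_i|\le2\rho_i^2$ and $\sigma_i^2\le4\rho_i^3$. Variables of degree $0$ are ignored.

Let $q_n(K)$ be the probability that propagation from $K$ succeeds, given $K\subseteq\phi$.

\begin{lemma}\label{lem:limit}
Let $K=K_n$ have $O(a)$ clauses and $x_n$ free clones, and let $D$ be the set of indices of its variables. If $x_n/a\to x$ and $\1{i\in D}\to\1{i\in J}$ for every $i$, then $q_n(K)\to q(x,J)$.
\end{lemma}

\begin{myproof}
\emph{Step 1: an exact formula.} Give every clone outside $K$ an independent exponential clock of rate $1/(2a)$. Match the selected clone to the next other unmatched clone whose clock rings. By lack of memory, this is a uniform choice.

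For $i\notin D$, let $E_i^n$ be the first ring among the clones of $v_i$; its rate is $\rho_i$. Let $\eta_i$ be the number of clones of $v_i$ whose sign is opposite to that of the first one to ring. Let $P_i(t)$ count the other clones of the same sign that have rung by time $t$, and put $P=\sum_{i\notin D}P_i$. Until the procedure stops, the number of active clones is
\[
X_n(t)=x_n+\sum_{i\notin D}(\eta_i-1)\1{E_i^n\le t}-P(t).
\]
Condition on the signs, on the first rings, and on the clocks counted by $P$. This determines $X_n$ and the whole conflict-free evolution. The clock of a clone that becomes active is still a fresh exponential at that moment. A conflict occurs when such a clock rings while its clone is active and not selected. Hence, with $T^n=\inf\{t:X_n(t)=0\}$,
\begin{equation}\label{eq:exact}
q_n(K)=\E\Big[\1{T^n<\infty}\exp\Big(-\frac12\int_0^{T^n}\frac{X_n(t)-1}a\,dt\Big)\Big].
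\end{equation}

\emph{Step 2: the limit of $X_n/a$.} All estimates are uniform on bounded time intervals. Write
\[
\frac{X_n(t)}a=\frac{x_n}a+t\sum_{i\notin D}\zeta_i+\sum_{i\notin D}Y_i(t)-\frac{P(t)}a,\qquad Y_i(t)=\frac{\eta_i-1}a\1{E_i^n\le t}-\zeta_it.
\]
We have $\sum_{i\in D}d_i=x_n+2|K|=O(a)$, so $\sum_{i\in D,\,i>I}\rho_i^2=O(\rho_I)$. It follows that $\sum_{i\notin D}\zeta_i\to\lambda-\sum_{i\in J}\theta_i^2$.

The number $\beta_i$ of clones of $v_i$ that have rung by time $t$ is $\mathrm{Bin}(d_i,u)$, where $u=1-e^{-t/(2a)}$. Given $\beta_i$, the variable $P_i(t)$ is $\mathrm{Bin}((\beta_i-1)^+,1/2)$. Therefore $\E P_i(t)=(d_i)_2u^2/4+O(\rho_i^3)$ and $\E P_i(t)^2\le(d_i)_2u^2$. Summing gives $\E P(t)=\ell t^2/4+o(a)$ and $\Var P(t)=O(a)$. Since $P$ is monotone,
\begin{equation}\label{eq:passive}
\frac{P(t)}a=\frac{\ell t^2}{4a}+o_P(1).
\end{equation}

Next, $Y_i(t)=\mathcal M_i(t)-\zeta_i(t-E_i^n)^+$. Here the $\mathcal M_i$ are independent martingales with predictable quadratic variation $\sigma_i^2\min(t,E_i^n)$. Choose $I_n\to\infty$ so slowly that $I_n=o(a)$ and $\sum_{i\le I_n}|\rho_i^3-\theta_i^3|\to0$. Let $\mathcal L=\{i>I_n\}\setminus D$. Then $\max_{\mathcal L}\rho_i\to0$ and $\sum_{\mathcal L}\rho_i^4\to0$. Using \eqref{eq:moments} and $d^2(d-3)=(d)_3-2d$, we get
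\[
\sum_{\mathcal L}\sigma_i^2\to\kappa,\qquad\sum_{\mathcal L}\zeta_i\rho_i=\kappa-\frac\ell{2a}+o(1).
\]

The jumps of $\sum_{\mathcal L}\mathcal M_i$ are uniformly $o(1)$. Its predictable quadratic variation is continuous and tends to $\kappa t$ in $L^1$, because $\E(t-E_i^n)^+\le\rho_it^2/2$. Under these conditions the martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives $\sum_{\mathcal L}\mathcal M_i\Rightarrow\sqrt\kappa B$.

The sum $\sum_{\mathcal L}\zeta_i\1{E_i^n\le s}$ has mean $s\sum_{\mathcal L}\zeta_i\rho_i+o(1)$ and variance $o(1)$. Integrating over $s\le t$,
\[
\sum_{\mathcal L}\zeta_i(t-E_i^n)^+=\Big(\kappa-\frac\ell{2a}\Big)\frac{t^2}2+o_P(1).
\]
The term with $\ell/a$ cancels against \eqref{eq:passive}. So $\sum_{\mathcal L}Y_i-P/a\Rightarrow\sqrt\kappa B(t)-\kappa t^2/2$.

For fixed $i\notin J$ we have $Y_i\Rightarrow\theta_i(\1{E_i\le t}-\theta_it)$. By Doob's inequality, the indices $I<i\le I_n$ contribute a process whose supremum has mean $O(\delta^{1/2}+\delta)$, where $\delta=\sum_{I<i\le I_n}\rho_i^3\to\sum_{i>I}\theta_i^3$. Letting $I\to\infty$ and using independence, we obtain $X_n/a\Rightarrow X$ in the Skorokhod topology.

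\emph{Step 3.} Couple the processes so that the convergence is almost sure. For each $\varepsilon>0$ we then have $T_\varepsilon-o(1)\le T^n\le T_{-\varepsilon}+o(1)$. Lemma~\ref{lem:hit} gives $T^n\to T_0$, and bounded convergence in \eqref{eq:exact} finishes the proof.
\end{myproof}

\subsection{The size of the core}

Call a literal $l$ \emph{failed} if $l\leadsto\bar l$. Call it \emph{calm} if propagation from $l$ succeeds within $\tau$ steps. A clone is failed or calm if its literal is.

For calm $l$, the true literals are exactly those reachable from $l$. So $l$ is not failed, and the negations of the literals reachable from $l$ have at most $\tau$ clones in total.

\begin{lemma}\label{lem:calm}
There is a constant $C$ such that, for all large $n$ and all $i$, each literal of $v_i$ is calm with probability at least $1-Cd_i/a$.
\end{lemma}

\begin{myproof}
Let $b$ be a large constant. Put $s=b/a$ and $\gamma_j=d_j(\E e^{-s(\eta_j-1)}-1)$. Then
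\[
\sum_j\gamma_j=-\frac{sQ}2+\sum_jd_j\E\psi(s(\eta_j-1)).
\]
For fixed $j$, the $j$th term of the last sum divided by $2a$ tends to $\theta_j\psi(b\theta_j)$. For $j>I$ use $\psi(y)\ge e^{-|y|}y^2/2$ and \eqref{eq:moments}. These terms, divided by $2a$, contribute at least $e^{-2b\rho_I}\kappa b^2/2-o(1)$. Letting $I\to\infty$ gives $\sum_j\gamma_j\ge2a(\Psi(b)-o(1))$.

Also $\gamma_j\le3(e^s-1)$ for every $j$. This is clear if $d_j\le3$. If $d_j\ge4$, then $\E e^{-s(\eta_j-1)}\le e^{-s/2}\cosh^3(s/2)\le1$ for small $s$.

Let $A_k$ be the number of active clones after $k$ steps. Put $H_k=e^{-sA_k}$, or $H_k=0$ after a conflict. Stop at the first time $k^*$ when there is a conflict, or $A_k=0$, or $A_k\ge a$, or $k=\lfloor\tau\rfloor$. Before that time at most $\tau+1$ variables have been touched. Matching to a passive clone only increases $H_k$. So the conditional expectation of $H_{k+1}-H_k$ is at least
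\[
\frac{H_k}{S-2k-1}\Big(\sum_j\gamma_j-3(\tau+1)(e^s-1)-a\Big).
\]
Here $(\tau+1)(e^s-1)\sim b\ell$, while $\ell=O(a)$ and $\Psi(b)/b\to\infty$. So we can fix $b$ such that the bracket is at least $a$ for large $n$. The drift is then at least $e^{-b}a/S=e^{-b}/(2\tau)$. Optional stopping yields
\[
\E(1-H_{k^*})+\frac{e^{-b}}{2\tau}\E k^*\le1-H_0\le\frac{bd_i}a.
\]
If the literal is not calm, then $1-H_{k^*}\ge1-e^{-b}$ or $k^*=\lfloor\tau\rfloor$. Markov's inequality completes the proof.
\end{myproof}

\begin{lemma}\label{lem:core}
The core has $O_P(\ell)$ clauses.
\end{lemma}

\begin{myproof}
Let $N_{\rm nc}$ be the number of clones that are not calm, and $N_{\rm core}$ the number of clones in the core. Lemma~\ref{lem:calm} gives $\E N_{\rm nc}=O(\sum d_i^2/a)=O(\tau)$. So it suffices to show, for every constant $A$, that
\begin{equation}\label{eq:switch}
\E\big[N_{\rm core}\1{N_{\rm nc}\le A\tau}\big]=O(\ell).
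\end{equation}

Fix the signs, and write $l_c$ for the literal of a clone $c$. Given distinct clauses $\{c,c'\}$ and $\{g,g'\}$ of $\phi$, let $\phi'$ be obtained by replacing them with $\{c,g\}$ and $\{c',g'\}$. The map $(\phi,c,g)\mapsto(\phi',c,c')$ is an involution. We apply it to triples in which $N_{\rm nc}(\phi)\le A\tau$, the clause $\{c,c'\}$ is in the core, and $g,g'$ are calm. For given $\phi$ and $c$ there are at least $S-2A\tau$ choices of $g$. The clause $\{g,g'\}$ is not in the core, since all clones of the core are failed.

We claim that $c$ and $c'$ are failed in $\phi'$. A shortest path from $l_c$ to $\bar l_c$ in $\phi$ uses only clauses of the core. It uses no arc leaving $\bar l_c$ or entering $l_c$, so it avoids both arcs of $\{c,c'\}$. Thus it survives in $\phi'$. The same holds for $c'$.

We also claim that $\phi'$ has at most $(A+2)\tau$ failed clones. Suppose $l$ is failed in $\phi'$ but not in $\phi$. Consider the first new arc on a path from $l$ to $\bar l$. It shows that, in $\phi$, the literal $l$ reaches one of $\bar l_c,\bar l_{c'},\bar l_g,\bar l_{g'}$. The first two are impossible: $l\leadsto\bar l_c$ would give $l\leadsto\bar l_c\leadsto l_c\leadsto\bar l$, and similarly for $c'$. Hence $\bar l$ is reachable from $l_g$ or $l_{g'}$. Such literals $l$ have at most $2\tau$ clones in total, which proves the claim.

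Each matching $\phi'$ therefore occurs in at most $(A+2)^2\tau^2$ image triples. As the matching is uniform, the left side of \eqref{eq:switch} is at most $(A+2)^2\tau^2/(S-2A\tau)$. This is $O(\ell)$, because $\tau^2/S=\ell/2$ and $\tau=o(S)$.
\end{myproof}

\subsection{Counting contradictory components}

Give the clauses independent exponential \emph{lengths} of mean $1$. Let $N_M$ be the number of contradictory components with total length at most $M\ell$ and at most $2M\ell$ clauses. By Lemma~\ref{lem:core} and the law of large numbers,
\begin{equation}\label{eq:trunc}
\lim_{M\to\infty}\limsup_n\big|\SAT-\Pr[N_M=0]\big|=0.
\end{equation}

To state the limits of the factorial moments of $N_M$ we need some notation. A \emph{pattern} $\mathcal H$ is a kernel on abstract variables $1,\dots,v$, where variable $u$ has $k_u\ge3$ labelled clones, all of them used. If it has $e$ clauses, put
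\[
h_{\mathcal H}(L)=\frac1{2^e\,v!\,\prod_uk_u!}\cdot\frac{L^{e-1}}{(e-1)!}.
\]
On the compact space $\mathbb N\cup\{\infty\}$, let $\pi_k$ be the measure with mass $\theta_i^k$ at $i$ and mass $\kappa\1{k=3}$ at $\infty$.

Let $\mathbf i=(i_u)$ be a tuple in this space whose finite entries are distinct and form the set $U$. For $L>0$, let $J$ be the random set that contains $U$ and contains each other $i$ independently with probability $L\theta_i^2/(1+L\theta_i^2)$. Then $\sum_{i\in J}\theta_i<\infty$ almost surely. Put
\[
G(\mathbf i,L)=e^{\lambda L}\prod_i\Big((1+L\theta_i^2)^{\1{i\notin U}}e^{-L\theta_i^2}\Big)\;\E\,q\Big(2\kappa L+2\sum_{i\in J}\theta_i,\,J\Big).
\]
Finally, let $m_0(M)=1$ and
\[
m_j(M)=\sum_{\mathcal H_1,\dots,\mathcal H_j}\int_{[0,M]^j}\prod_{s=1}^jh_{\mathcal H_s}(L_s)\int G(\mathbf i,L)\prod_u\pi_{k_u}(di_u)\;dL_1\cdots dL_j.
\]
Here $L=L_1+\dots+L_j$, the index $u$ runs over the variables of all $j$ patterns, and the inner integral is over tuples with distinct finite entries.

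\begin{lemma}\label{lem:moments}
For fixed $M$ and $j$ we have $\E(N_M)_j\to m_j(M)$. Moreover, $m_j(M)\le C_M^j$ for a constant $C_M$ independent of $j$.
\end{lemma}

\begin{myproof}
\emph{Step 1: summing over subdivisions.} By Lemma~\ref{lem:key}, $\E(N_M)_j$ is a sum over tuples $(K_1,\dots,K_j)$ of strong subformulas with no common variables and with $|K_s|\le2M\ell$. A tuple with union $K$ contributes $\Pr[K\subseteq\phi]\,q_n(K)$ times the probability that all $j$ lengths are at most $M\ell$. Since $\ell^2=o(S)$, formula \eqref{eq:prob} gives $\Pr[K\subseteq\phi]\sim(4S)^{-|K|}$ uniformly.

Let $K_s$ have kernel $H_s$ with $e_s$ clauses, and let $A_s$ index its subdividing variables. These can be arranged along the clauses of $H_s$ in $(e_s+|A_s|-1)!/(e_s-1)!$ ways. The length of $K_s$ has a Gamma distribution with shape $e_s+|A_s|$. So the number of arrangements times the probability that the length is at most $M\ell$ equals
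\[
\int_0^M\frac{\ell^{e_s}L_s^{e_s-1}}{(e_s-1)!}(\ell L_s)^{|A_s|}e^{-\ell L_s}\,dL_s.
\]
Each $i\in A_s$ has $2(d_i)_2$ choices of signed clones and adds one clause. It thus contributes the factor $2(d_i)_2/(4S)=\omega_i/\ell$, where $\omega_i=(d_i)_2/(4a^2)$. Note that $\omega_i\le\rho_i^2$, $\omega_i\to\theta_i^2$, and $\sum\omega_i=\ell\nu$. Using $\ell/(4S)=1/(8a^2)$ and summing over the disjoint sets $A_s$, we get
\begin{equation}\label{eq:sum}
\E(N_M)_j=(1+o(1))\sum_{H_1,\dots,H_j}\int_{[0,M]^j}\prod_{s=1}^j\frac{L_s^{e_s-1}}{(8a^2)^{e_s}(e_s-1)!}\;G_n\,dL_1\cdots dL_j,
\end{equation}
where
\[
G_n=e^{-\ell L}\prod_{i\notin U_n}(1+L\omega_i)\;\E\Big[q_n(K)\prod_s\1{e_s+|A_s|\le2M\ell}\Big].
\]
Here $U_n$ indexes the variables of the kernels. In the expectation, each $i\notin U_n$ is independently put into $A_s$ with probability $L_s\omega_i/(1+L\omega_i)$, and otherwise into none of the sets. By \eqref{eq:exact}, $q_n(K)$ depends only on the variables of $K$ and on the number of its free clones, so this is well defined.

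\emph{Step 2: uniform bounds.} We have $G_n\le e^{\ell(\nu-1)L}\le e^{(|\lambda|+1)L}$ for large $n$. A set of $2e$ clones can be signed and matched in $4^e(2e-1)!!\le8^ee!$ ways. Hence, for fixed $y>0$, the sum over all kernels satisfies
\begin{align*}
\sum_H\frac{(y/8a^2)^{|H|}}{|H|!}&\le\prod_i\Big(1+\sum_{k\ge3}\binom{d_i}k\Big(\frac{\sqrt y}a\Big)^k\Big)\\
&\le\exp\Big(\sum_i(2\sqrt y\rho_i)^3e^{2\sqrt y\rho_i}\Big)=O(1).
\end{align*}
Taking $y=M$ gives $\limsup\E(N_M)_j\le C_M^j$. Taking $y=2M$ shows that the terms with $\sum e_s>e_0$ contribute $O(2^{-e_0})$ to \eqref{eq:sum}. It remains to find the limit for fixed patterns.

\emph{Step 3: fixed patterns.} A kernel arises in exactly $v!\prod k_u!$ ways from a pattern together with an embedding of its variables and clones. So the patterns $\mathcal H_1,\dots,\mathcal H_j$ contribute to the sum in \eqref{eq:sum}
\[
\int_{[0,M]^j}\prod_sh_{\mathcal H_s}(L_s)\sum_{\mathbf i\text{ distinct}}G_n\prod_u\frac{(d_{i_u})_{k_u}}{(2a)^{k_u}}\;dL_1\cdots dL_j.
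\]
By Definition~\ref{def:critical} and Lemma~\ref{lem:scales}, the measure with masses $(d_i)_k/(2a)^k$ converges weakly to $\pi_k$. Tuples with a repeated entry larger than $I$ have mass $O(\sum_{i>I}\rho_i^6)$. So the product measures on distinct tuples converge weakly to $\prod\pi_{k_u}$ restricted to tuples with distinct finite entries. As $G_n$ is bounded, it suffices to prove that $G_n\to G(\mathbf i,L)$ along any sequence of distinct tuples converging to $\mathbf i$.

The factor in front of the expectation is $e^{\ell(\nu-1)L}\prod_i(1+L\omega_i)^{\1{i\notin U_n}}e^{-L\omega_i}$. Each term of this product converges. The terms with $i>I$ multiply to $\exp(-O(\rho_I^2+\sum_{i>I}\rho_i^4))$. So this factor has the required limit.

The mean and variance of $|A_s|$ are at most $M\ell\nu$, so the indicators equal $1$ w.h.p. Put $A=\bigcup A_s$ and $D=U_n\cup A$. The number of free clones is
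\[
x_n=\sum_{i\in U_n}d_i-2\sum_se_s+\sum_{i\in A}(d_i-2).
\]
The indices $i>I$ contribute to $x_n/a$ a sum with variance $O(\sum_{i>I}\rho_i^4)$ and mean $2L\sum_{i>I}(d_i)_3/(8a^3)+O(\rho_I)+o(1)$. Letting $n\to\infty$ and then $I\to\infty$, this contribution tends to $2\kappa L$ in probability. Therefore, jointly,
\[
x_n/a\Rightarrow2\kappa L+2\sum_{i\in J}\theta_i,\qquad(\1{i\in D})_i\Rightarrow(\1{i\in J})_i.
\]
Take a coupling with almost sure convergence. Lemma~\ref{lem:limit} and bounded convergence give $G_n\to G(\mathbf i,L)$.
\end{myproof}

\begin{proposition}\label{prop:window}
If $\mathbf d$ is critical with parameters $(\lambda,\kappa,\theta)$, then
\begin{equation}\label{eq:general}
\SAT\to\Phi(\lambda,\kappa,\theta):=\lim_{M\to\infty}\sum_{j\ge0}\frac{(-1)^jm_j(M)}{j!},
\end{equation}
and $\Phi(\lambda,\kappa,\theta)<1$.
\end{proposition}

\begin{myproof}
By Lemma~\ref{lem:moments} and the Bonferroni inequalities, $\Pr[N_M=0]$ converges to the series in \eqref{eq:general}. By \eqref{eq:trunc}, both limits in \eqref{eq:general} exist and are equal.

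The pattern $(u\vee u),(\bar u\vee\bar w),(w\vee w)$ contributes a positive amount to $m_1(M)$, since $q>0$. By the Cauchy--Schwarz inequality, $\liminf\Pr[N_M\ge1]\ge m_1^2/(m_1+m_2)>0$.
\end{myproof}

\subsection{The case $\Delta^3=o(R)$ and the uniform model}

\begin{proposition}\label{prop:gauss}
The series \eqref{eq:Phi} converges absolutely. If $\Lambda\to\lambda$ and $\Delta^3=o(R)$, then $\SAT\to\Phi(\lambda)<1$.
\end{proposition}

\begin{myproof}
With $a=R^{1/3}/2$, the sequence is critical with parameters $(\lambda,1,0)$. Only patterns with all $k_u=3$ contribute, and $G=e^{\lambda L}q_\lambda(2L)$. The functions $h_{\mathcal H}$ of these patterns sum to $h(L)=\sum_rc_rL^{3r-1}/(3r-1)!$. So for $j\ge1$, as $M\to\infty$, the number $m_j(M)$ increases to
\[
\int_0^\infty h^{*j}(L)e^{\lambda L}q_\lambda(2L)\,dL,\qquad h^{*j}(L)=\sum_r\frac{L^{3r-1}}{(3r-1)!}\,[z^r]\Big(\sum_kc_kz^k\Big)^j.
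\]
Thus \eqref{eq:general} becomes \eqref{eq:Phi} once we show that these integrals, divided by $j!$, have a finite sum.

By the exponential formula, $(2r)!\,288^r[z^r]\exp(\sum c_kz^k)$ counts signed matchings on $2r$ variables whose connected components are all strong. Each variable has at most six admissible signings, so there are at most $6^{2r}(6r-1)!!\le288^r(3r)!$ of them. Hence
\[
\sum_{j\ge1}\frac{h^{*j}(L)}{j!}\le\sum_{r\ge1}\frac{3rL^{3r-1}}{(2r)!}=\frac32\sqrt L\,\sinh(L^{3/2}).
\]

To bound $q_\lambda(x)$, fix $t_0>0$. Put $p(t)=(t_0-t)/2$ and $t^*=\min(T_0,t_0)$. Since $p(t^*)X(t^*)=0$, integration by parts gives
\[
\frac12\int_0^{t^*}X\,dt=\frac{t_0x}2+\int_0^{t^*}p\,dB+\int_0^{t^*}p(t)(\lambda-t)\,dt.
\]
The variable $\exp(-\int_0^{t^*}p\,dB-\frac12\int_0^{t^*}p^2dt)$ has mean $1$. It follows that
\[
q_\lambda(x)\le\exp\big(-t_0x/2+t_0^3/8+|\lambda|t_0^2/4\big).
\]
With $x=2L$ and $t_0=\frac32\sqrt L$ we get $q_\lambda(2L)\le\exp(-\frac{69}{64}L^{3/2}+|\lambda|L)$. Since $69/64>1$, the sum is finite.
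\end{myproof}

\noindent{\it Proof of Corollary~\ref{cor:uniform}.}
Let $\phi^*$ have $m$ clauses whose $2m$ literals are independent and uniform. Given its degrees, $\phi^*\sim\CM$. The sums $\sum(d_i)_2$ and $R$ have means $(2m)_2/n$ and $(2m)_3/n^2$, and variances $O(n)$. Also $\Delta=O_P(\log n)$. So $Q=(4\lambda+o_P(1))n^{2/3}$ and $R=(8+o_P(1))n$. By Proposition~\ref{prop:gauss}, $\phi^*$ is satisfiable with probability $\Phi(\lambda)+o(1)$.

A given clause is a \emph{loop}, that is, repeats a variable, with probability $1/n$. If it lies in the core, then its first literal is failed in the formula formed by the other clauses, as in the proof of Lemma~\ref{lem:core}. That literal is uniform and independent of the other clauses. By Lemma~\ref{lem:calm}, it is failed with probability $o(1)$. So w.h.p.\ no loop is in the core, and deleting loops and duplicate clauses does not change satisfiability.

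This deletes $O_P(1)$ clauses and leaves a formula that is uniform given its size. Start once from $m$ clauses and once from $m+\lceil\sqrt n\rceil$ clauses. Monotonicity in the number of clauses gives matching upper and lower bounds.\hfill$\Box$\vspace{3mm}

Bollob\'as et al.\ \cite{BBCKW} proved that, for $\lambda$ above an absolute constant, the probability in Corollary~\ref{cor:uniform} is $\exp(-\Theta(\lambda^3))$. The corollary also shows that $\Phi$ is nonincreasing. Therefore
\begin{equation}\label{eq:right}
\Phi(\lambda)>0\ \text{ for all }\lambda,\qquad\lim_{\lambda\to\infty}\Phi(\lambda)=0.
\end{equation}

\section{Satisfiability of $\CM$, when $\Lambda\to+\infty$}\label{sec:super}

We move the degree sequence back into the window using two operations.

\begin{lemma}\label{lem:mono}
The probability of satisfiability does not decrease if the clones of a variable are split among several new variables, or if two variables of degree $1$ are added.
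\end{lemma}

\begin{myproof}
For splitting, keep the matching and the signs, and give the new variables the value of the old one.

For two new clones, a uniform matching is obtained as follows. With probability $1/(S+1)$ match them together. Otherwise break a uniform clause and match them to its two clones in random order. In both cases the new variables can satisfy the new clauses.
\end{myproof}

\begin{proposition}\label{prop:super}
If $\Lambda\to+\infty$, then w.h.p.\ $\phi\sim\CM$ is unsatisfiable.
\end{proposition}

\begin{myproof}
Let $Q_0,R_0,\Lambda_0$ be the initial values, and put $\varepsilon=\Lambda_0^{-1/2}$. While $\Delta^3>\varepsilon R$, split a variable of maximum degree into variables of degree $1$.

As long as $Q>0$ we have $\Delta\ge4$. So one split multiplies $R$ by at most $1-2\varepsilon/9$. It lowers $Q$ by $\Delta(\Delta-1)\le(9R/2)^{2/3}$. The total loss in $Q$ is thus bounded by a geometric series with sum $O(R_0^{2/3}/\varepsilon)=o(Q_0)$. The process therefore ends with $\Delta^3\le\varepsilon R$ and $\Lambda\ge\Lambda_0/2$. In particular, $R\to\infty$.

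Fix $\lambda$. Adding two variables of degree $1$ lowers $Q$ by $4$ and leaves $R$ and $\Delta$ unchanged. Repeating this, we reach $\Lambda=\lambda+o(1)$. By Lemma~\ref{lem:mono} and Proposition~\ref{prop:gauss}, $\limsup\SAT\le\Phi(\lambda)$. Now let $\lambda\to\infty$ and use \eqref{eq:right}.
\end{myproof}

Propositions~\ref{prop:sub}--\ref{prop:super} and \eqref{eq:right} prove Theorem~\ref{thm:main}.

\section{Satisfiability of $\CX$}\label{sec:iid}

The sum of $n$ independent copies of $\xi$ is even with probability $(1+(\E(-1)^\xi)^n)/2$. This equals $1$ or tends to $1/2$. So tightness and statements holding w.h.p.\ are unaffected by the parity condition.

\subsection{The case $\E\xi^2\ne3\E\xi$ or $\E\xi^2=\infty$}

\begin{proposition}\label{prop:off}
Let $\phi\sim\CX$. If $\E\xi(\xi-3)<0$, then w.h.p.\ $\phi$ is satisfiable. If $0<\E\xi(\xi-3)\le\infty$, then w.h.p.\ it is unsatisfiable.
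\end{proposition}

\begin{myproof}
In the first case $\E\xi^2<\infty$, so $\Delta=o_P(\sqrt n)$ and $R\le\Delta\sum d_i^2=o_P(n^{3/2})$. Also $Q/n$ tends to a negative constant. Thus $\Lambda\to-\infty$ in probability, and Proposition~\ref{prop:sub} applies.

In the second case fix $k\ge4$. Split each variable of degree $d$ into $\lfloor d/k\rfloor$ variables of degree $k$ and one of degree $d\bmod k$. Let $g_k(d)$ be their total contribution to $Q$. Then $g_k(d)\ge\max(-2,\,d-k-2)$, and $g_k(d)=d(d-3)$ for $k>d$. By Fatou's lemma we can choose $k$ with $\E g_k(\xi)>0$. After the splitting, w.h.p.\ $Q\ge cn$ for some constant $c>0$. Then $S\le Q+(k+2)n=O(Q)$ and $R\le k^2S=O(Q)$. So $\Lambda\to\infty$, and we apply Lemma~\ref{lem:mono} and Proposition~\ref{prop:super}.
\end{myproof}

\subsection{The case $\E\xi^2=3\E\xi$}

Suppose that $\E\xi(\xi-3)=0$ and $F_\xi(x)=O(x^{-\alpha})$, where $2<\alpha\le3$. Summation by parts gives
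\begin{equation}\label{eq:truncated}
\begin{aligned}
\E\big[\xi(\xi-3)\1{\xi<y}\big]&=-\E\big[\xi(\xi-3)\1{\xi\ge y}\big]=O(y^{2-\alpha}),\\
\E\big[\xi^k\1{\xi<y}\big]&=O(y^{k-\alpha})\qquad(k>\alpha).
\end{aligned}
\end{equation}
Truncating at a large multiple of $n^{1/\alpha}$, we obtain
\begin{equation}\label{eq:tight}
\Delta=O_P(n^{1/\alpha}),\qquad Q=O_P(n^{2/\alpha}),\qquad R=O_P(n^{3/\alpha})\ \text{ if }\alpha<3.
\end{equation}

\begin{proposition}\label{prop:light}
If $\E\xi^2=3\E\xi$ and $F_\xi(x)=O(x^{-3})$, then $\SAT\to\Phi(0)$.
\end{proposition}

\begin{myproof}
If $\E\xi^3=\infty$, then $R/n\to\infty$ in probability. By \eqref{eq:tight} with $\alpha=3$, we get $\Delta^3=o_P(R)$ and $\Lambda=o_P(1)$.

If $\E\xi^3<\infty$, then $R/n\to\E(\xi)_3>0$ and $\Delta=o_P(n^{1/3})$. The variable $\xi(\xi-3)$ is centred and has a finite moment of order $3/2$. So $Q=o_P(n^{2/3})$ by the Marcinkiewicz--Zygmund law of large numbers, and the same two conclusions hold. In both cases Proposition~\ref{prop:gauss} applies.
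\end{myproof}

For $2<\alpha<3$, let $\theta_1>\theta_2>\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity $\alpha x^{-\alpha-1}dx$. Define
\begin{equation}\label{eq:palpha}
\lambda_\theta=\lim_{\varepsilon\downarrow0}\Big(\sum_{\theta_i>\varepsilon}\theta_i^2-\frac{\alpha\,\varepsilon^{2-\alpha}}{\alpha-2}\Big),\qquad p_\alpha=\E\,\Phi(\lambda_\theta,0,\theta).
\end{equation}
The limit exists as a compensated Poisson sum. Almost surely $\sum\theta_i^3<\infty=\sum\theta_i^2$.

\begin{proposition}\label{prop:heavy}
Let $\E\xi^2=3\E\xi$, and let \eqref{eq:tail} hold with $2<\alpha<3$. Then $\SAT$ is bounded away from $0$ and $1$ for large $n$. If $F_\xi(x)\sim cx^{-\alpha}$, it tends to $p_\alpha$.
\end{proposition}

\begin{myproof}
\emph{Upper bound.} Take $a$ to be a constant multiple of $n^{1/\alpha}$. By \eqref{eq:tight}, every subsequence has a further subsequence along which $(Q/(4a^2),R/(8a^3),(\rho_i))$ converges in distribution. By Fatou's lemma, the limit can be written as $(\lambda,\kappa+\sum\theta_i^3,\theta)$ with $\kappa\ge0$.

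Before conditioning on parity, the number of $i$ with $\rho_i\ge\varepsilon$ is binomial with mean of order $\varepsilon^{-\alpha}$. Letting $\varepsilon\to0$ shows that $\sum\theta_i^2=\infty$ almost surely. Pass to a coupling with almost sure convergence and apply Proposition~\ref{prop:window}. Along the subsequence,
\begin{equation}\label{eq:mix}
\SAT\to\E\,\Phi(\lambda,\kappa,\theta)<1.
\end{equation}

\emph{Lower bound.} Fix a small $\varepsilon>0$ and put $y=\varepsilon n^{1/\alpha}$. For independent degrees, the event $\Delta<y$ has probability bounded away from $0$. Condition on it. By \eqref{eq:tail} and \eqref{eq:truncated}, for large $n$,
\[
\E Q\le-c_1\varepsilon^{-\alpha}y^2,\qquad\Var Q\le c_2\varepsilon^{-\alpha}y^4,\qquad\E R\le c_2\varepsilon^{-\alpha}y^3,
\]
with positive constants independent of $\varepsilon$. So $\Lambda\le-c_3\varepsilon^{-\alpha/3}$ with conditional probability at least $9/10$. Also $S$ is even with conditional probability at least $1/2-o(1)$. Both events hold with conditional probability at least $1/3$. For small $\varepsilon$, Proposition~\ref{prop:sub} then makes $\phi$ satisfiable with probability at least $1/2$.

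\emph{The limit.} Let $F_\xi(x)\sim cx^{-\alpha}$ and $2a=(cn)^{1/\alpha}$. First ignore parity. Since $nF_\xi(2ax)\to x^{-\alpha}$, the points $\rho_i$ converge to the Poisson process above. By \eqref{eq:truncated}, the variables with $\rho_i\le\varepsilon$ contribute to $Q/(4a^2)$ a sum with mean tending to $-\alpha\varepsilon^{2-\alpha}/(\alpha-2)$ and with variance $O(\varepsilon^{4-\alpha})$. Their contribution to $R/(8a^3)$ has mean $O(\varepsilon^{3-\alpha})$. Letting $\varepsilon\to0$ identifies the limiting parameters as $(\lambda_\theta,0,\theta)$.

If $\xi$ takes only one parity, there is no conditioning. Otherwise, omit the first $k$ sampled degrees, with $k$ fixed; this does not change the limit. Given the remaining degrees, $S$ is even with probability $1/2+O(|\E(-1)^\xi|^k)$. Letting $k\to\infty$ shows that the conditioning does not change the limiting law. Now \eqref{eq:mix} gives the limit $p_\alpha$, and the two bounds above give $0<p_\alpha<1$.
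\end{myproof}

Propositions~\ref{prop:off}--\ref{prop:heavy} prove Theorem~\ref{thm:iid}.

\end{document}
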